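\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Epi}{\mathrm{Epi}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The periodic Goodwillie tower on suspensions]{The $v_n$-periodic Goodwillie tower on Suspensions and Arbitrary Wedges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at every prime and every height $h\geq 1$, the connected finite complexes $X$ for which the $v_h$-periodic Goodwillie tower of $\Sigma X$ converges: they are exactly those whose reduced Morava $K$-theory has dimension at most one. After $K(h)$-localisation, the same criterion holds for all connected spaces. We also show that the tower diverges on the wedge of any two simply-connected finite complexes which are not $K(h)$-acyclic.
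\end{abstract}

\maketitle

\section{Introduction and main results}

The comparison theorems of Behrens--Rezk \cite{BR,BR2} and Heuts \cite{heuts} recover the unstable $v_h$-periodic homotopy groups of a space from its cochains or chains, provided that its Goodwillie tower converges in periodic homotopy. It is therefore important to know when this happens. In this paper we settle the question for suspensions of connected finite complexes, and we prove divergence for very general wedges.

Fix a prime $p$, a height $h\geq 1$, and a finite complex $V$ of type $h$ with $p$-power torsion homology and a $v_h$ self-map $v\colon\Sigma^dV\to V$. Let $\Phi_v$ be the associated telescopic functor, so that $\pi_*\Phi_vY=v^{-1}\pi_*\Map_*(V,Y)$. We write $P_nY$ for the stages of the Goodwillie tower of the identity, and $D_nY=\Omega^\infty\mathbf D_nY$ for its layers, where $\mathbf D_nY=(\partial_n\mathrm{id}\wedge Y^{\wedge n})_{h\Sigma_n}$. Spaces are pointed, Morava $K$-theory is reduced, and its dimension is taken over $K(h)_*$.

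\begin{definition}
The $v_h$-periodic Goodwillie tower of $Y$ \emph{converges} if
\[\Phi_vY\longrightarrow\holim_n\Phi_vP_nY\]
is an equivalence. It is \emph{finite} if $\Phi_vD_nY\simeq0$ for all large $n$. Replacing $\Phi_v$ by $L_{K(h)}\Phi_v$ gives the same notions for the \emph{$K(h)$-local tower}.
\end{definition}

Our starting points are the following two results, from \cite{AM} and \cite{BH}.

\begin{theorem}[Arone--Mahowald]\label{thm:AM}
The $v_h$-periodic tower of a sphere $S^m$, $m\geq1$, converges, and $\Phi_vD_nS^m\simeq0$ for $n>2p^h$.
\end{theorem}

\begin{theorem}[Brantner--Heuts]
The $v_h$-periodic tower is infinite and divergent on a finite wedge of two or more simply-connected spheres. The same holds for the Moore space $S^\ell/p$ if $h=1$, $p$ is odd and $\ell\geq5$.
\end{theorem}

Further families have been treated since. Convergence is known $K(h)$-locally for special unitary and symplectic groups \cite{BR2}, and for finite $H$-spaces at height one in the setting of \cite{kjaer}. Heuts \cite{heuts} proves it for the image of a sphere under Bousfield's functor $\Theta$. He also shows that the periodic homotopy of the double suspension of a type $h$ complex with a $v_h$ self-map is the direct sum of its layers. Boyde and Taggart \cite{BT} extend the divergence on wedges of spheres to certain polyhedral products.

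Our main result is a complete criterion for suspensions.

\begin{theorem}\label{thm:main}
Let $X$ be a connected finite complex, or more generally a connected space for which $L_{T(h)}\Sigma^\infty X$ is dualisable. The following are equivalent:
\begin{enumerate}
\item[(a)] The $v_h$-periodic Goodwillie tower of $\Sigma X$ converges.
\item[(b)] The $v_h$-periodic Goodwillie tower of $\Sigma X$ is finite.
\item[(c)] $\dim K(h)_*X\leq1$.
\end{enumerate}
In this case $\Phi_v\Sigma X\simeq\Phi_vP_{2p^h}\Sigma X$. Each of \textup{(a)} and \textup{(b)} implies \textup{(c)} for every connected space $X$.
\end{theorem}

The next theorem says when the finiteness hypothesis can be removed.

\begin{theorem}\label{thm:general}
For the $K(h)$-local tower, conditions \textup{(a)}, \textup{(b)} and \textup{(c)} are equivalent for every connected space $X$. For the $v_h$-periodic tower, they are equivalent for every connected $X$ if and only if $h=1$.
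\end{theorem}

For wedges we need no suspension hypothesis.

\begin{theorem}\label{thm:wedges}
Let $X$ and $Y$ be simply-connected spaces, neither of which is $K(h)$-acyclic. Suppose that $X$ is a finite complex, or more generally that $\dim K(h)_*\Omega X\geq2$. Then the $v_h$-periodic and the $K(h)$-local towers of $X\vee Y$ are infinite and divergent.
\end{theorem}

The Moore space $S^\ell/p^r$ has two-dimensional $K(h)$-homology for every $h\geq 1$. For a finite complex $X$ and large $h$, the dimensions of $K(h)_*X$ and $\widetilde H_*(X;\FF_p)$ agree. Theorem \ref{thm:main} therefore gives:

\begin{corollary}
\begin{enumerate}
\item The $v_h$-periodic tower of $S^\ell/p^r$ is infinite and divergent for all primes $p$, all $h,r\geq1$ and all $\ell\geq2$.
\item For a connected finite complex $X$, the tower of $\Sigma X$ converges at all heights if and only if $\Sigma X$ is $p$-locally a sphere or a point.
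\end{enumerate}
\end{corollary}

At a fixed height there are other convergent examples. At $p=2$ we may take $X=K(\ZZ/2,h)$, by \cite{RW,CSY}. For $p=2$ and $h=1$ we may take the question mark complex $S^m\cup_2e^{m+1}\cup_\eta e^{m+3}$.

To prove divergence, we find a wedge of two suspensions which splits off $\Sigma X$ naturally after looping, and then use the Hilton--Milnor argument of \cite{BH}. The splitting is a variant of those of Wu \cite{wu} and Selick--Wu \cite{SW}. This occupies Sections \ref{sec:tools} and \ref{sec:div}.

Convergence needs a different idea, because (c) gives no control over the ordinary homology of the layers, on which the argument of \cite{AM} relies. In Section \ref{sec:transfer} we show that natural maps which are equivalences on spheres remain periodic homology equivalences on the spaces in (c). In Section \ref{sec:conv} we apply this to the fibrations of James and Toda. This reduces the problem to high suspensions, where a stable splitting solves it. For ordinary spheres, the relation between the EHP sequence and the Goodwillie tower was developed by Behrens \cite{behrens}.

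\begin{remark}
For $h\geq2$, we do not obtain a criterion for the $v_h$-periodic tower of $\Sigma X$ when $\dim K(h)_*X\leq1$ and $L_{T(h)}\Sigma^\infty X$ is not dualisable. Proposition \ref{prop:telescope} shows that Morava $K$-theory cannot provide one.
\end{remark}

\section{Periodic Homotopy of Suspensions}\label{sec:tools}

All limits, colimits and natural transformations are understood in the $\infty$-categorical sense. Let $\DD$ denote Spanier--Whitehead duality and take $T(h)=v^{-1}\DD V$. By \cite{kuhn}, the spectrum $\Phi_vY$ is $T(h)$-local and has the form $\DD V\wedge\Phi Y$. There are natural equivalences
\begin{gather}
\Phi_vY\simeq\colim_k\Sigma^{-kd}\Sigma^\infty\Map_*(V,Y),\label{eq:colim}\\
\Phi_v\Omega^\infty E\simeq T(h)\wedge E,\qquad \Phi_v\Map_*(A,Y)\simeq\DD A\wedge\Phi_vY\quad(A\text{ finite}).\label{eq:basic}
\end{gather}

To treat both towers at once, we let $R$ denote either $T(h)$ or $K(h)$ and put
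\[\Psi=L_R\Phi_v.\]
As $V$ has type $h$, we have $L_{K(h)}\Phi_v\simeq L_h\Phi_v$, and $L_h$ is smashing. So in both cases $\Psi$ preserves finite limits and filtered colimits as a functor to spectra, and hence commutes with $P_n$. It inverts $p$-local equivalences of simply-connected spaces, and $\pi_*\Psi Y$ has period $d$. For connected $Z_i$, the Hilton--Milnor theorem gives a natural equivalence
\begin{equation}\label{eq:HM}
\Psi\Sigma(Z_1\vee\dots\vee Z_k)\simeq\bigoplus_{w\in\mathbf L_k}\Psi\Sigma w(Z_1,\dots,Z_k).
\end{equation}
Here $\mathbf L_k$ is a basis of Lie words on $k$ letters, and a word $w$ is evaluated as a smash product of $|w|$ factors.

By a \emph{$\Gamma$-space} or \emph{$\Gamma$-spectrum} we mean a reduced functor, from pointed spaces to pointed spaces or spectra, which preserves sifted colimits. Such a functor is determined by its values on finite pointed sets. A $\Gamma$-space preserves $k$-connected spaces, because these have simplicial models which are trivial in degrees $\leq k$. The class of $\Gamma$-spaces is closed under colimits, finite products and composition.

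Geometric realisation preserves fibre sequences with levelwise connected base. Hence the fibre of a map of $\Gamma$-spaces is a $\Gamma$-space whenever the target has connected values. By induction on cells, it also follows that $\Map_*(V,-)$ commutes with realisations of $(\dim V)$-connected spaces.

Let $\Epi$ be the category of nonempty finite sets and surjections. The diagonal maps make $X^{\wedge\bullet}\colon I\mapsto\Sigma^\infty X^{\wedge I}$ a diagram on $\Epi^{\mathrm{op}}$. For a $\Gamma$-spectrum $F$, let $c_IF$ be the spectrum of natural maps $\Sigma^\infty(-)^{\wedge I}\to F$. For any diagram of spectra $M$ on $\Epi^{\mathrm{op}}$, put
\[F\langle M\rangle=\int^{I\in\Epi}c_IF\wedge M(I).\]
We use the following form of Pirashvili's theorem \cite{pirashvili}:
\begin{equation}\label{eq:coend}
F(X)\simeq F\langle X^{\wedge\bullet}\rangle .
\end{equation}
Indeed, the corepresentable functor $\Sigma^\infty X^{I}$ is the sum of the $\Sigma^\infty X^{\wedge I'}$ over nonempty $I'\subseteq I$. So the smash powers are compact generators of $\Gamma$-spectra, and $c_IF$ is a retract of $F(I_+)$. For $F=\Sigma^\infty(-)^{\wedge I'}$ we have $c_IF=\Sigma^\infty_+\Epi(I',I)$, and \eqref{eq:coend} is the Yoneda lemma. In particular, every $\Gamma$-spectrum preserves $R$-equivalences.

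The next lemma is a variant of a result of Eldred--Heuts--Mathew--Meier \cite{EHMM}.

\begin{lemma}\label{lem:real}
The functor $\Psi$ commutes with realisations of simplicial simply-connected spaces. In particular, $A\mapsto\Psi\Sigma(A\wedge Z)$ is a $\Gamma$-spectrum for every connected $Z$.
\end{lemma}

\begin{proof}
It suffices to treat $\Phi_v$. Let $c=\dim V$. For $c$-connected spaces the claim follows from \eqref{eq:colim}. In general there is a fibre sequence
\[|\tau_{>c}Y_\bullet|\to|Y_\bullet|\to|\tau_{\leq c}Y_\bullet|,\]
and $\Phi_v\tau_{>c}Y_n\simeq\Phi_vY_n$. The base is built by finitely many fibre sequences from the spaces $|K(\pi_jY_\bullet,j)|$, $2\leq j\leq c$. These are infinite loop spaces of $H\ZZ$-modules, so $\Phi_v$ annihilates them by \eqref{eq:basic}.
\end{proof}

The following statement goes back to Bousfield \cite{bousfield97,bousfield}; see also \cite{BHS}. We give a short proof covering both choices of $R$.

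\begin{lemma}\label{lem:whitehead}
The functor $\Psi\Sigma$ sends $R$-equivalences of connected spaces to equivalences.
\end{lemma}

\begin{proof}
Call a functor on connected spaces \emph{invariant} if it has this property. By Lemma \ref{lem:real}, the functor $\Psi\Sigma(-\wedge Z)$ is invariant for each connected $Z$. Hence $\Psi\Sigma^2$ is invariant. Changing one smash factor at a time, so is $X\mapsto\Psi\Sigma X^{\wedge j}$ for each $j\geq2$.

Let $S^1_\bullet$ be the simplicial circle and consider the assembly map
\[S^1_\bullet\wedge\Psi\Sigma X\longrightarrow\Psi\Sigma(S^1_\bullet\wedge X).\]
By \eqref{eq:HM}, its cofibre in each simplicial degree is a sum of functors $\Psi\Sigma X^{\wedge j}$ with $j\geq2$. By Lemma \ref{lem:real}, its realisation is a map $\Sigma\Psi\Sigma X\to\Psi\Sigma^2X$. The target and the cofibre of this map are invariant, and so its source is invariant too.
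\end{proof}

\begin{lemma}\label{lem:nonzero}
If $Z$ is connected and not $R$-acyclic, then $\Psi\Sigma Z^{\wedge j}\not\simeq0$ for some $j\geq1$.
\end{lemma}

\begin{proof}
Otherwise the $\Gamma$-spectrum $A\mapsto\Psi\Sigma(A\wedge Z)$ vanishes on finite sets, by \eqref{eq:HM}, and hence on spheres. Then
\[L_R(T(h)\wedge Z)\simeq\Psi QZ\simeq\colim_k\Sigma^{-k}\Psi\Sigma^kZ\simeq0,\]
so $Z$ is $R$-acyclic.
\end{proof}

\section{Divergence on Suspensions and Wedges}\label{sec:div}

We first combine Lemma \ref{lem:nonzero} with the argument of \cite[Corollary 3.3]{BH}.

\begin{proposition}\label{prop:criterion}
Let $Y$ be a space and let $Z_1,Z_2$ be reduced functors from spaces to connected spaces. Suppose that $\Psi\Sigma(Z_1(A)\vee Z_2(A))$ is a retract of $\Psi(A\wedge Y)$, naturally in $A$, and that no smash power of $Z_1(S^0)\wedge Z_2(S^0)$ is $R$-acyclic. Then $\Psi Y\to\holim_n\Psi P_nY$ is not an equivalence, and none of the maps $\pi_*\Psi Y\to\pi_*\Psi P_nY$ is injective.
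\end{proposition}

\begin{proof}
The tower $\Psi P_nY$ is the Goodwillie tower of $A\mapsto\Psi(A\wedge Y)$, evaluated at $S^0$. So it suffices to prove both claims for the retract $\bigoplus_{w\in\mathbf L_2}F_w$ of this functor, where $F_w=\Psi\Sigma w(Z_1,Z_2)$.

The functor $F_w$ is the diagonal of a functor of $|w|$ variables which is reduced in each of them. Thus $P_nF_w\simeq0$ for $n<|w|$, by \cite[Lemma 3.2]{goodwillie}. For each $j\geq 1$, some word contains both letters exactly $j$ times. Applying Lemma \ref{lem:nonzero} to all smash powers of $Z_1(S^0)\wedge Z_2(S^0)$, we see that $F_w(S^0)\not\simeq0$ for infinitely many $w$. This proves the second claim.

The map to the limit of the tower is
\[\bigoplus_wF_w(S^0)\longrightarrow\prod_w\holim_nP_nF_w(S^0).\]
If it were an equivalence, then so would be each of its retracts $F_w(S^0)\to\holim_nP_nF_w(S^0)$, and hence also $\bigoplus_wF_w(S^0)\to\prod_wF_w(S^0)$. This is impossible, since by periodicity infinitely many of the $F_w(S^0)$ have nonzero homotopy in one common degree.
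\end{proof}

Let $\beta\in\ZZ[\Sigma_q]$ be the Dynkin element, which acts on tensors by
\[u_1\otimes\dots\otimes u_q\longmapsto[\dots[u_1,u_2],\dots,u_q].\]
It satisfies $\beta^2=q\beta$.

\begin{lemma}\label{lem:idempotents}
Suppose that $\dim K(h)_*X\geq2$. For every sufficiently large prime $q$, there are orthogonal idempotents $e_1,e_2,e_3\in\ZZ_{(p)}[\Sigma_q]$ with $e_i\beta=\beta e_i=qe_i$, each acting nontrivially on $K(h)_*X^{\wedge q}$.
\end{lemma}

\begin{proof}
Take $q\geq5$ and $q\neq p$. Both $\mathbb Q$ and $\FF_p$ are splitting fields for $\Sigma_q$, and idempotents lift from $\FF_p[\Sigma_q]$ to $\ZZ_{(p)}[\Sigma_q]$ \cite[\S30]{CR}. Write $\beta/q$ as a sum of orthogonal primitive idempotents. Exactly $\dim\beta S$ of them act nontrivially on a given simple $\FF_p[\Sigma_q]$-module $S$. So we need a simple subquotient $S$ of $K(h)_*X^{\wedge q}$ with $\dim\beta S\geq3$.

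The projective module generated by $\beta$ is the Lie representation. Its character is induced from a faithful linear character of the group generated by $c=(1\,2\,\cdots\,q)$ \cite{klyachko}. Hence $\dim\beta S$ is the multiplicity of a primitive $q$th root of unity as an eigenvalue of $c$ on $S$. Since $c$ is conjugate to all its nontrivial powers, this multiplicity is $(\dim S-\dim S^c)/(q-1)$.

If $\dim S>1$, the alternating group has no nonzero fixed vector in $S$. That group is generated by $c$ and its conjugate by $(1\,2)$, so $\dim S^c\leq\frac12\dim S$. We obtain
\begin{equation}\label{eq:mult}
\dim\beta S\geq\frac{\dim S}{2(q-1)}.
\end{equation}

Fix an odd prime $\ell\neq p$. The cyclic group $C_\ell$ acts nontrivially on $K(h)_*X^{\wedge\ell}$: for independent homogeneous classes $x,y$, a generator sends $x^{\otimes(\ell-1)}\otimes y$ to $\pm y\otimes x^{\otimes(\ell-1)}$. When $p=2$, the switch map is $a\otimes b\mapsto b\otimes a+v_h\,Qb\otimes Qa$ for a derivation $Q$ with $Q^2=0$ \cite{wurgler}, and we choose $x$ with $Qx=0$.

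Let $k=\lfloor q/\ell\rfloor$. By the K\"unneth theorem, some simple subquotient $S$ of $K(h)_*X^{\wedge q}$ contains, over $\overline{\FF}_p$, a character of $C_\ell^{\,k}\subset\Sigma_q$ which is nontrivial on each factor. This character has at least $2^k$ conjugates under the normaliser, so $\dim S\geq2^k$. For large $q$, the right-hand side of \eqref{eq:mult} is then at least $3$.
\end{proof}

Fix such idempotents and put $e=e_1+e_2+e_3$ and $e_4=1-e$. In the next two lemmas we localise all spaces at $p$. Adding permutations along the suspension coordinate realises each $e_i$, on homology, by a natural self-map of $\Sigma X^{\wedge q}$. Let $Y_i(X)$ be its telescope, regarded as a functor of a variable connected space $X$. The pinch map gives a natural homology isomorphism, hence an equivalence,
\[\Sigma X^{\wedge q}\simeq Y_1\vee Y_2\vee Y_3\vee Y_4.\]
The following lemma adapts the method of \cite{wu} to spaces with nontrivial diagonal.

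\begin{lemma}\label{lem:retract}
The space $\Omega(Y_1\vee Y_2\vee Y_3)$ is a natural retract of $\Omega\Sigma X$.
\end{lemma}

\begin{proof}
Let $i$ and $r$ be the inclusion of $Y_1\vee Y_2\vee Y_3$ into $\Sigma X^{\wedge q}$ and the projection onto it. Let $\gamma\colon\Omega\Sigma X^{\wedge q}\to\Omega\Sigma X$ be the multiplicative extension of the iterated Samelson product. Let $H_q\colon\Omega\Sigma X\to\Omega\Sigma X^{\wedge q}$ be the James--Hopf map. On James constructions it sends $x_1\cdots x_m$ to the product of all $x_{j_1}\wedge\dots\wedge x_{j_q}$ with $j_1<\dots<j_q$, in lexicographic order. It suffices to show that
\[\phi=\Omega r\circ H_q\circ\gamma\circ\Omega i\]
is an isomorphism on homology with coefficients in $\FF_p$ and in $\mathbb Q$.

Put $U=\widetilde H_*X$. The algebras $H_*\Omega\Sigma X$ and $H_*\Omega\Sigma X^{\wedge q}$ are the tensor algebras $\TT(U)$ and $\TT(U^{\otimes q})$. Give both the decreasing filtration by the number of letters from $U$. It is finite in each degree, and $U$ is primitive in the associated graded Hopf algebra of $\TT(U)$. Hence $\gamma_*$ is filtered, and its associated graded is the algebra map extending $\beta$. The algebra map $\Omega(ir)_*$ induces $e$ on indecomposables, by the homology suspension, so its associated graded is $\TT(e)$.

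To compute $H_{q*}(u_1\cdots u_m)$, one distributes the iterated diagonal of each $u_j$ over the $q$-element subsets containing $j$. Any use of the reduced diagonal increases the number of letters. So $H_{q*}$ is filtered. Its associated graded $\eta$ is the signed sum over partitions of $\{1,\dots,m\}$ into blocks of size $q$, ordered by their least elements. Separating the first block gives
\[\eta(uw)=\sum(uw')_q\cdot\eta(w'')\qquad(u\in U),\]
where $\sum w'\otimes w''$ is the coproduct of $w$ in the associated graded and $(-)_q$ is the component of length $q$.

If $w$ lies in the subalgebra generated by the primitive elements $\beta U^{\otimes q}$, then every $w'$ has length divisible by $q$. For such $w$, the recursion gives $\eta(zw)=z\cdot\eta(w)$ for all $z\in U^{\otimes q}$. By induction, the associated graded of $(H_q\gamma)_*$ is $\TT(\beta)$. That of $\phi_*$ is therefore the restriction of $\TT(e\beta e)=\TT(qe)$ to $\TT(eU^{\otimes q})$, which is invertible.
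\end{proof}

For simply-connected spaces $Y$ and $Y'$, there is a natural fibre sequence \cite{ganea}
\begin{equation}\label{eq:ganea}
\Sigma(\Omega Y\wedge\Omega Y')\longrightarrow Y\vee Y'\longrightarrow Y\times Y'.
\end{equation}
After applying $\Psi$, the two inclusions into the wedge split it naturally.

\begin{lemma}\label{lem:wedge}
Let $X$ be connected with $\dim K(h)_*X\geq2$. There are reduced endofunctors $Z_1,Z_2$ of connected spaces such that $\Psi\Sigma(Z_1\vee Z_2)$ is a retract of the functor $\Psi\Sigma$, and $K(h)_*Z_i(X)\neq0$ for $i=1,2$.
\end{lemma}

\begin{proof}
Choose idempotents as in Lemma \ref{lem:idempotents}. By Lemma \ref{lem:retract} and \eqref{eq:ganea}, the functor $\Psi\Sigma(\Omega Y_1\wedge\Omega(Y_2\vee Y_3))$ is a retract of $\Psi\Sigma$. The pinch map and the two projections make $\Sigma\Omega Y_2\vee\Sigma\Omega Y_3$ a natural retract of $\Sigma\Omega(Y_2\vee Y_3)$. So we may take
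\[Z_1=\Omega Y_1\wedge\Omega Y_2,\qquad Z_2=\Omega Y_1\wedge\Omega Y_3.\]
For $i\leq3$ we have $K(h)_*Y_i(X)\neq0$, and hence $K(h)_*\Omega Y_i(X)\neq0$ by the bar construction.
\end{proof}

Let $E_h$ be Morava $E$-theory. We will twice use the following observation.
\begin{equation}\label{eq:E}
\parbox{0.85\textwidth}{The spectrum $L_{K(h)}(E_h\wedge\mathbf D_nY)$ depends only on the $E_h$-module $L_{K(h)}(E_h\wedge Y)$, and it vanishes exactly when $K(h)_*\mathbf D_nY=0$.}
\end{equation}

\begin{theorem}\label{thm:div}
If $\dim K(h)_*Y\geq2$, then the tower $\Psi P_nY$ is infinite. If moreover $Y=\Sigma X$ with $X$ connected, then it diverges.
\end{theorem}

\begin{proof}
For divergence, apply Proposition \ref{prop:criterion} to the functors $A\mapsto Z_i(A\wedge X)$ given by Lemma \ref{lem:wedge}.

For the first claim it suffices to take $R=K(h)$. By \eqref{eq:E} we may replace $Y$ by $\Sigma^2Y$, and so assume again that $Y=\Sigma X$ with $X$ connected. The $q$th layer of the functor $\Psi\Sigma(-)^{\wedge q}$ is $\Psi Q\Sigma(-)^{\wedge q}$, so that of its retract $\Psi Y_1$ is $\Psi QY_1$. By Lemma \ref{lem:retract}, the nonzero spectrum $\Psi QY_1(X)$ is a retract of $\Psi D_q\Sigma X$. This holds for all large primes $q$.
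\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wedges}]
The towers are infinite by Theorem \ref{thm:div}. Neither $\Omega X$ nor $\Omega Y$ is $K(h)$-acyclic.

Suppose that $X$ is finite and $\dim K(h)_*\Omega X=1$. Then the unreduced $K(h)$-homology of $\Omega X$ has even Euler characteristic $\chi$, whereas the Serre spectral sequence of the path fibration gives $\chi(X)\cdot\chi=1$. So $\dim K(h)_*\Omega X\geq2$ in all cases.

Put $Z(A)=\Omega(A\wedge X)\wedge\Omega(A\wedge Y)$. By \eqref{eq:ganea}, the spectrum $\Psi\Sigma Z(A)$ is a natural retract of $\Psi(A\wedge(X\vee Y))$. Apply Lemma \ref{lem:wedge} to the space $Z(S^0)$, and then Proposition \ref{prop:criterion} to the functors $Z_i\circ Z$.
\end{proof}

For countable complexes, the splitting need not be natural.

\begin{corollary}
Let $Y$ be a countable complex. Suppose there is a map $g\colon\Sigma X\to Y$, with $X$ connected and $\dim K(h)_*X\geq2$, such that $\Omega g$ has a left homotopy inverse. Then the $v_h$-periodic tower of $Y$ diverges.
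\end{corollary}

\begin{proof}
The groups $\pi_j\Phi_vY$ and $\pi_j\Phi_vP_nY$ are countable, and $\lim^1$ of a tower of countable groups is zero or uncountable \cite{gray66}. Convergence would thus give $\pi_j\Phi_vY\cong\lim_n\pi_j\Phi_vP_nY$. If the limit of a tower of groups is countable, it injects into some stage. By periodicity, $\pi_*\Phi_vY\to\pi_*\Phi_vP_nY$ would then be injective for some $n$. Since $\Phi_vg$ is split injective, the same would hold for $\Sigma X$. This contradicts Lemma \ref{lem:wedge} and Proposition \ref{prop:criterion}.
\end{proof}

For example, this applies to the space of ordered configurations of $k\geq3$ points in $\mathbb R^m$, $m\geq3$. Forgetting a point is a fibration with a section, whose fibre is a wedge of $k-1$ spheres.

\begin{proposition}\label{prop:telescope}
For $h\geq2$ there is a connected $K(h)$-acyclic space $X$ such that the $v_h$-periodic tower of $\Sigma X$ diverges.
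\end{proposition}

\begin{proof}
Let $C$ be the fibre of $\mathbb S_{(p)}\to L_h\mathbb S$. Then $C\wedge C\simeq C$ and $K(h)_*C=0$. The failure of the telescope conjecture \cite{BHLS} means that $T(h)_*C\neq0$. By Bousfield \cite{bousfield}, every spectrum is $T(h)$-equivalent to a suspension spectrum. So there is a connected space $Z$ with $L_{T(h)}\Sigma^\infty Z\simeq L_{T(h)}\Sigma C$. Take $X=Z\vee Z$ and apply Proposition \ref{prop:criterion} with $R=T(h)$ and $Z_1(A)=Z_2(A)=A\wedge Z$.
\end{proof}

\section{Goodwillie Towers on Homology Spheres}\label{sec:transfer}

\begin{definition}
A connected space $X$ is \emph{thin of parity $\epsilon\in\ZZ/2$} if $K(h)_*X$ has dimension at most one and is concentrated in degrees of parity $\epsilon$. When $R=T(h)$, we also require $L_{T(h)}\Sigma^\infty X$ to be dualisable.
\end{definition}

Smash products and suspensions of thin spaces are thin, with the evident parities. Let $\sigma_n$ denote the $\Sigma_n$-module $\FF_p\otimes\mathrm{sgn}^\epsilon$.

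\begin{lemma}\label{lem:thin}
Let $X$ be thin of parity $\epsilon$.
\begin{enumerate}
\item Every simple subquotient of the $\Sigma_n$-module $R_*X^{\wedge n}$ is isomorphic to $\sigma_n$.
\item $\Psi D_nX\simeq0$ for $n>2p^h$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $R=K(h)$. Then (1) follows from the K\"unneth theorem. The module $L_{K(h)}(E_h\wedge X)$ is zero or a shift of $E_h$ \cite[Proposition 8.4]{HSt}, so (2) follows from \eqref{eq:E} and Theorem \ref{thm:AM}.

Now let $R=T(h)$. A dualisable $T(h)$-local spectrum $Z$ with $K(h)_*Z=0$ is zero. To see this, apply the nilpotence theorem \cite{HS} to the smash product of $\mathrm{End}(Z)$ with a height $h$ telescope which is a ring spectrum.

For (1), apply this to the summand of $L_{T(h)}\Sigma^\infty X^{\wedge n}$ cut out by a primitive idempotent belonging to a simple module other than $\sigma_n$. For (2), apply it to $L_{T(h)}\mathbf D_nX$. This spectrum is dualisable because $T(h)$-local homotopy orbits of finite groups agree with homotopy fixed points \cite{kuhntate}.
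\end{proof}

The following proposition is the main tool for convergence. It compares $X$ with spheres although there need be no useful map between them.

\begin{proposition}\label{prop:vanishing}
Let $F$ be a $\Gamma$-spectrum with connective values such that $H\FF_p\wedge F(S^m)\simeq0$ for all large $m$ of parity $\epsilon$. Let $X$ be thin of parity $\epsilon$. Then $F(X)$ is $R$-acyclic, and so is
\[\bigl(\partial_nF\wedge(\Sigma^{-a}\Sigma^\infty X)^{\wedge n}\bigr)_{h\Sigma_n}\]
for every $n\geq1$ and every even integer $a$.
\end{proposition}

\begin{proof}
The spectra $c_IF$ are connective, so $M\mapsto F\langle M\rangle$ preserves colimits and $k$-connective objects. We regard abelian groups as Eilenberg--Mac Lane spectra. For a spectrum $N$ with $\Sigma_n$-action, let $N[n]$ be the diagram with value $N$ on sets of size $n$ and value zero elsewhere.

\emph{Step 1: $F\langle\sigma_n[n]\rangle\simeq0$ for all $n$.} We argue by induction on $n$, varying the dimension of the sphere as in \cite{AM}. For large $m$ of parity $\epsilon$, let $M=H\FF_p\wedge(S^m)^{\wedge\bullet}$. Then $F\langle M\rangle\simeq0$ by \eqref{eq:coend}. The only nonzero homotopy groups of $M$ are $\pi_{mk}M=\sigma_k[k]$, so $F\langle\tau_{\geq mn}M\rangle\simeq0$ by induction. It follows that
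\[\Sigma^{mn}F\langle\sigma_n[n]\rangle\simeq\Sigma F\langle\tau_{\geq m(n+1)}M\rangle.\]
Thus $F\langle\sigma_n[n]\rangle$ is $m$-connective for arbitrarily large $m$, and vanishes.

\emph{Step 2.} Call a diagram $\mathcal M$ of abelian $p$-groups on $\Epi^{\mathrm{op}}$ \emph{admissible} if:
\begin{itemize}
\item every simple subquotient of the $\Sigma_n$-module $\mathcal M(n)$ is $\sigma_n$;
\item each $x\in\mathcal M(I)$ is sent to zero by all surjections $I'\to I$ with $|I'|$ sufficiently large.
\end{itemize}
A finitely generated subdiagram of an admissible diagram has finite values and vanishes on large sets. It therefore has a finite filtration with quotients of the form $\sigma_n[n]$. By Step 1 and passage to filtered colimits, $F\langle\mathcal M\rangle\simeq0$.

\emph{Step 3.} Let $M$ be a diagram of spectra such that every $\pi_jM$ is admissible. By Step 2, we have $F\langle\tau_{\geq j}M\rangle\simeq F\langle\tau_{\geq k}M\rangle$ for all $k\geq j$. This spectrum is $k$-connective for all $k$, hence zero. Since $M$ is the colimit of the $\tau_{\geq j}M$ as $j\to-\infty$, we conclude that $F\langle M\rangle\simeq0$.

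\emph{Step 4.} Take $M=R\wedge X^{\wedge\bullet}$. Its homotopy groups are $p$-groups and satisfy the first condition by Lemma \ref{lem:thin}. Any class in $R_*X^{\wedge I}$ comes from $X_0^{\wedge I}$ for a finite connected subcomplex $X_0\subseteq X$. Every map $X_0^{\wedge I}\to X_0^{\wedge I'}$ is null once $|I'|>|I|\dim X_0$, because its target is $(|I'|-1)$-connected. This gives the second condition, and hence $R\wedge F(X)\simeq F\langle M\rangle\simeq0$.

Finally, $\partial_n$ preserves colimits, and $\partial_n\Sigma^\infty(-)^{\wedge I}$ is $\Sigma^\infty_+\Sigma_n$ if $|I|=n$ and zero otherwise. Differentiating \eqref{eq:coend} therefore gives $(\partial_nF\wedge N)_{h\Sigma_n}\simeq F\langle N[n]\rangle$. Step 3 applies to $N[n]$ for $N=R\wedge(\Sigma^{-a}\Sigma^\infty X)^{\wedge n}$, since $a$ is even.
\end{proof}

For a functor $G$ from spaces to spaces, define its \emph{tails} by
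\[t_nG=\fib(\Psi G\to P_n\Psi G).\]
The construction $t_n$ preserves fibre sequences. For connected $X$, the spectrum $t_nG(X)$ depends only on the restriction of $G$ to connected spaces.

\begin{proposition}\label{prop:transfer}
Let $f\colon G\to G'$ be a map of $\Gamma$-spaces which is a $p$-local equivalence on $S^m$ for all large $m$ of parity $\epsilon$. Suppose that $G$ is naturally a loop space on connected spaces. If $X$ is thin of parity $\epsilon$, then $t_nG(X)$ is a retract of $t_nG'(X)$ for every $n$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:vanishing}, applied to $\cof(\Sigma^\infty f)$, the map $f_X$ is an $R$-equivalence of connected spaces. So $\Psi\Sigma f_X$ is an equivalence by Lemma \ref{lem:whitehead}.

Next we show that $\Psi\Sigma f$ induces equivalences on all layers at $X$. Choose an even integer $a\geq\dim V$. The $\Gamma$-spaces $\Sigma G\Sigma^a$ and $\Sigma G'\Sigma^a$ have $a$-connected values. Hence
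\[F=\cof\bigl(\Sigma^\infty\Map_*(V,\Sigma G\Sigma^a)\to\Sigma^\infty\Map_*(V,\Sigma G'\Sigma^a)\bigr)\]
is a $\Gamma$-spectrum, and it satisfies the hypotheses of Proposition \ref{prop:vanishing}. Let $C=\cof(\Phi_v\Sigma f)$. By \eqref{eq:colim}, we have $C\circ\Sigma^a\simeq\colim_k\Sigma^{-kd}F$. Since $\partial_n(C\circ\Sigma^a)\simeq\partial_nC\wedge(S^a)^{\wedge n}$, the $n$th layer of $C$ at $X$ is
\[\colim_k\Sigma^{-kd}\bigl(\partial_nF\wedge(\Sigma^{-a}\Sigma^\infty X)^{\wedge n}\bigr)_{h\Sigma_n}.\]
This is $R$-acyclic, as required.

It follows that the second map in
\[t_nG(X)\longrightarrow t_n(\Omega\Sigma G)(X)\longrightarrow t_n(\Omega\Sigma G')(X)\]
is an equivalence. The first map has a left inverse because $G$ is naturally a loop space. The composite factors through $t_nG'(X)$, which proves the claim.
\end{proof}

\section{Convergence on Homology Spheres}\label{sec:conv}

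Call a space $Y$ \emph{settled} if $\Psi Y\to\Psi P_nY$ is an equivalence for all large $n$, that is, if its tower is finite and convergent. We start with high suspensions. The retraction in the following proof is the basic device of Bousfield and Kuhn \cite{bousfield,kuhn}.

\begin{lemma}\label{lem:high}
There is an integer $k$ such that $\Sigma^kX$ is settled for every thin $X$.
\end{lemma}

\begin{proof}
Consider the natural map
\[\Map_*(V,Y)\longrightarrow\Omega^\infty\Phi_vY\simeq\colim_j\Map_*(\Sigma^{jd}V,Y).\]
It becomes an equivalence after applying $\Phi_v$, by \eqref{eq:basic}, because $v$ is a $T(h)$-equivalence and $\Phi_vY$ is $T(h)$-local. It factors naturally through $Q\Map_*(V,Y)$. Hence $\DD V\wedge\Psi Y$ is a natural retract of $\Psi Q\Map_*(V,Y)$.

For $k$ sufficiently large in terms of $V$, B\"odigheimer \cite{bodigheimer} gives a splitting
\[\Sigma^\infty\Map_*(V,\Sigma^kX)\simeq\bigoplus_{m\geq1}\Sigma^\infty(C_m\wedge X^{\wedge m})_{h\Sigma_m},\]
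natural in the connected space $X$, where the $C_m$ are relative configuration spaces. Thus $\DD V\wedge\Psi\Sigma^k$ is a retract of a sum $\bigoplus_mF_m$ in which $F_m$ is $m$-homogeneous. We obtain injections
\[\pi_*\bigl(\DD V\wedge t_n\Sigma^k(X)\bigr)\longrightarrow\bigoplus_{m>n}\pi_*F_m(X),\]
compatible as $n$ varies.

If $X$ is thin, the left-hand side is independent of $n\geq2p^h$, by Lemma \ref{lem:thin}. The intersection of the groups on the right is zero. So $\DD V\wedge t_n\Sigma^k(X)\simeq0$ for these $n$, and the $R$-local spectrum $t_n\Sigma^k(X)$ vanishes.
\end{proof}

To remove suspensions, we use the James construction $J$ and its filtration $J_k$, all of which are $\Gamma$-spaces. The James--Hopf map is constant on $J_{k-1}$, so there is a natural sequence
\begin{equation}\label{eq:james}
J_{k-1}Y\longrightarrow JY\xrightarrow{\ H_k\ }J(Y^{\wedge k}).
\end{equation}
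By the theorems of James and Toda (see \cite{toda,neisendorfer}), this is a $p$-local fibre sequence for $Y=S^m$ if $k=2$ and $m$ is odd, or if $k=p$ and $m$ is even. We also need Toda's second fibration in a form which is natural for all spaces. We follow Gray's approach \cite{gray85}.

\begin{lemma}\label{lem:toda}
Let $p$ be odd. There is a natural map
\[\tau\colon\Omega J_{p-1}(\Sigma X)\longrightarrow\Omega\Sigma^{p-1}X^{\wedge p}\]
with a natural nullhomotopy of its restriction to $\Omega\Sigma X$, such that the resulting map $X\to\fib(\tau)$ is a $p$-local equivalence for $X=S^{2n-1}$, $n\geq2$.
\end{lemma}

\begin{proof}
Put $Y=\Sigma X$, $B=J_{p-1}Y$ and $W=\fib(J_{p-2}Y\to B)$. The space $B$ is obtained from $J_{p-2}Y$ by attaching the contractible space $(CX)^{p-1}$ along the subspace $A$ of points with some coordinate in $X$. Pulling back the path fibration of $B$ over this pushout gives natural equivalences
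\[\Sigma W\simeq\cof(A\times\Omega B\to\Omega B)\simeq Y^{\wedge(p-1)}\wedge(\Omega B)_+.\]
The factor $Y^{\wedge(p-1)}$ has at least two suspension coordinates. Using the evaluation $\Sigma^2\Omega B\to\Sigma^2\Omega^2\Sigma^2X\to\Sigma^2X$, we get a natural map
\[\rho\colon\Sigma W\longrightarrow Y^{\wedge(p-1)}\wedge\Omega B\longrightarrow Y^{\wedge(p-1)}\wedge X\simeq\Sigma^{p-1}X^{\wedge p}.\]
Let $\tau$ be the composite of $\Omega B\to W$ with the adjoint of $\rho$. It is canonically null on $\Omega J_{p-2}Y$, and hence on $\Omega Y$.

Now let $X=S^{2n-1}$ and use $\ZZ_{(p)}$-coefficients. The ring $H^*B$ is $\ZZ_{(p)}[b]/b^p$. Hence $H^*\Omega B$ is the tensor product of an exterior algebra on a class $x$ of degree $2n-1$ and a divided power algebra on a class $y$ of degree $2np-2$.

In the Serre spectral sequence of $\Omega B\to W\to J_{p-2}Y$, only the fibre contributes in total degree $2np-2$. So $H_{2np-2}\Omega B\to H_{2np-2}W$ is onto. The map $\rho$ is onto on $H_{2np-1}$, since it restricts to an equivalence on $Y^{\wedge(p-1)}\wedge X$. Therefore $\tau^*$ sends the generator of $H^{2np-2}\Omega S^{2np-1}$ to a unit multiple of $y$.

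Both cohomology rings are torsion-free, so $H^*\Omega B$ is free over $H^*\Omega S^{2np-1}$ on $1$ and $x$. By the Eilenberg--Moore spectral sequence, $H^*\fib(\tau)$ is exterior on $x$. This class restricts to a generator of $H^{2n-1}X$, which proves the lemma.
\end{proof}

\begin{theorem}\label{thm:conv}
The suspension of every thin space is settled.
\end{theorem}

\begin{proof}
We prove by downward induction on $s\geq1$ that $\Sigma^sZ$ is settled for all thin $Z$. Lemma \ref{lem:high} starts the induction. By a lemma of Arone--Kankaanrinta (see \cite[Lemma 2.4]{BH}),
\[t_n\bigl(\Omega^a\Sigma^b(-)^{\wedge j}\bigr)(X)\simeq\Sigma^{-a}\,t_{\lfloor n/j\rfloor}\mathrm{id}\,(\Sigma^bX^{\wedge j}).\]
So these tails vanish for large $n$ exactly when $\Sigma^bX^{\wedge j}$ is settled.

Assume the claim for $s+1$, and hence for all larger integers. Put $X=\Sigma^{s-1}Z$. Then $\Sigma^2X$ and all the spaces $\Sigma(\Sigma X)^{\wedge k}$ are settled. For $k\geq2$, looping \eqref{eq:james} gives a natural map
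\[f_k\colon\Omega J_{k-1}\Sigma(-)\longrightarrow G_k:=\fib\bigl(\Omega J\Sigma(-)\to\Omega J((\Sigma-)^{\wedge k})\bigr).\]
The last functor has connected values on all pointed spaces, so $f_k$ is a map of $\Gamma$-spaces. By the inductive hypothesis, $t_nG_k(X)\simeq0$ for large $n$.

\emph{Case 1: $p=2$, or $X$ has even parity.} The map $f_2$ is a $p$-local equivalence on large spheres of the parity of $X$. Its source is $\Omega\Sigma$, so Proposition \ref{prop:transfer} shows that $\Sigma X$ is settled.

\emph{Case 2: $p$ is odd and $X$ has odd parity.} The map $f_p$ is a $p$-local equivalence on large odd spheres. By Proposition \ref{prop:transfer}, we have $t_n(\Omega J_{p-1}\Sigma)(X)\simeq0$ for large $n$. The space $\Sigma^{p-1}X^{\wedge p}=\Sigma^{ps-1}Z^{\wedge p}$ is settled because $ps-1\geq s+1$. Hence $t_n\fib(\tau)(X)\simeq0$ for large $n$. The space $\Sigma X^{\wedge2}=\Sigma^s(\Sigma^{s-1}Z^{\wedge2})$ is settled by Case 1.

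The nullhomotopy of Lemma \ref{lem:toda} and the map $H_2$ define a natural map
\[g\colon J(-)\longrightarrow\fib(\tau)\times J((-)^{\wedge2}).\]
It is a map of $\Gamma$-spaces, since the target of $\tau$ has connected values. On a large odd sphere $S^m$, it is a map over $J(S^{2m})$. By \eqref{eq:james}, the induced map of fibres is $S^m\to\fib(\tau)$, which is a $p$-local equivalence by Lemma \ref{lem:toda}. So Proposition \ref{prop:transfer} applies to $g$. We have shown that the tails of its target vanish at $X$ for large $n$. Hence so do those of $J$, and $\Sigma X$ is settled.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
For either tower and any connected $X$, Theorem \ref{thm:div} shows that each of (a) and (b) implies (c). Conversely, (c) says that $X$ is thin, provided that $R=K(h)$ or that $L_{T(h)}\Sigma^\infty X$ is dualisable. Theorem \ref{thm:conv} then gives (a) and (b), and the tower is constant from stage $2p^h$ onwards by Lemma \ref{lem:thin}.

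For $h=1$ the two towers coincide, since the telescope conjecture holds at height one. For $h\geq2$, Proposition \ref{prop:telescope} provides a connected space which satisfies (c) but not (a).
\end{proof}

\end{document}
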